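# Sarnak's density hypothesis for GL(n) in the spectral aspect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sarnak's density hypothesis predicts how rarely the Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$ with Laplace eigenvalue at most $T^2$ can violate the Ramanujan conjecture at a fixed prime. It was previously known for $n\le 3$.

We prove it for every $n$, with a larger saving than predicted when $n\ge3$. The main step is a mean value theorem for Dirichlet polynomials of length up to $T^n$. Its proof shares some features with a union bound argument from the theory of division algebra codes.

Combined with a theorem of Jana and Kamber, this shows that $\mathrm{SL}_n(\mathbb Z[1/p])$ acts on $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ with the optimal Diophantine exponent.

## I. Introduction

In [12] Jana and Kamber studied how quickly an orbit of $\mathrm{SL}_n(\mathbb Z[1/p])$ becomes dense in $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$, a question raised by Ghosh, Gorodnik and Nevo [9]. They showed that the generic rate is the best possible one, provided that in all ranks
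$$\sum_{\varphi\in\mathcal F_T}|\lambda_\varphi(p^l)|^2\ll_{p,\varepsilon}(Tp^l)^\varepsilon\big(T^d+p^{l(n-1)}\big),\qquad d=\frac{(n+2)(n-1)}2. \tag{1}$$
Here $\mathcal F_T$ is the family of Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$ with Laplace eigenvalue at most $T^2$. Its size is asymptotic to a constant times $T^d$ [18].

Inequality (1) is the spectral aspect of Sarnak's density hypothesis [20]. In counting form, it says that $O(T^{d-(n+2)\sigma+\varepsilon})$ of these forms have a Satake parameter at $p$ of modulus at least $p^\sigma$.

The hypothesis is known for $n=2$ [19] and $n=3$ [4], [6]. For general $n$, Matz and Templier [17] obtain a saving $T^{-c\sigma}$ with an unspecified $c>0$. Rankin–Selberg methods [14] give strong bounds when $\sigma$ is close to $1/2$, but not when it is small.

More is known for other families. Blomer [3], Assing and Blomer [1], and Assing, Blomer and Nelson [2] treat growing level, and Jana [11] treats forms ordered by analytic conductor. For towers of covers, the relation between density and lattice point counting is developed in [21], [10], [15].

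In this work we prove (1) for all $n$ and improve the counting form to $O(T^{d-2n\sigma+\varepsilon})$. Both statements follow from a mean value theorem for Dirichlet polynomials whose length can reach $T^n$, the typical analytic conductor in the family.

A related count appears in the analysis of space-time codes by Luzzi, Vehkalahti and Gorodnik [16]. They organize a union bound over an order by right ideals, replace the sum over units by a volume in the Lie group, and arrive at a piecewise linear problem on a Weyl chamber.

We regard the integer matrices defining the Hecke operators as codewords and bound the overlaps of their $1/T$-neighbourhoods by a lattice point count that also runs over right ideals and ends in a piecewise linear problem. In a division algebra, the nonvanishing determinant would rule out all overlaps up to determinant $T^n$. The order $M_n(\mathbb Z)$ has zero divisors and its unit group is not cocompact, so overlaps do occur. We show that on average they cost only logarithms and a divisor function.

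The other ingredient is a multiplicity argument in the spirit of Sarnak and Xue [21]. Each cusp form generates about $T^{n(n-1)/2}$ orthogonal functions that are nearly constant at scale $1/T$. The use of small real neighbourhoods in place of congruence subgroups follows [13], [11].

## II. Notation and preliminaries

Throughout, $n\ge2$, $T\ge2$ and $N=n(n-1)/2$, so that $n^2-N=d+1$. Implied constants depend only on $n$ and, where it appears, on $\varepsilon$. We write $u^+=\max(u,0)$, and $\tau_n(m)$ for the number of ordered factorizations of $m$ into $n$ positive integers. Matrices carry the operator norm.

### A. Lattices

Let $L$ be a Euclidean lattice of rank at most $n$, with successive minima $s_1\le s_2\le\cdots$. Let $\nu_L(R)$ be the number of its vectors of length at most $R$. We use the following standard facts [7], [22]. The lattice has a basis with $|v_i|\asymp s_i$, and
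$$\prod_i s_i\asymp\operatorname{covol}(L),\qquad \nu_L(R)\asymp\prod_i\max(1,R/s_i). \tag{2}$$
The *shape* of a lattice of rank $n$ is the vector $x$ with $x_i=\lfloor\log s_i\rfloor$. We put
$$E(x)=\sum_{i>j}(x_i-x_j).$$

Let $G=\mathrm{GL}_n^+(\mathbb R)$. Let $X=G/\mathrm{SL}_n(\mathbb Z)$ be the space of lattices in $\mathbb R^n$, and $X_1$ the subspace of lattices of covolume one, with its invariant probability measure $dL$. We normalize the Haar measure of $G$ so that it induces $dL\,dv/v$ on $X$, where $v$ is the covolume.

The Siegel set $\mathfrak S$ consists of the products $kau$, where

- $k\in\mathrm{SO}(n)$;
- $a=\operatorname{diag}(a_1,\dots,a_n)$ is positive, with $\det a=1$ and $a_i\le2a_{i+1}$;
- $u$ lies in a fixed bounded fundamental domain for $U(\mathbb R)/U(\mathbb Z)$, with $U$ the upper unitriangular group.

By reduction theory [5], the map $g\mapsto g\mathbb Z^n$ sends $\mathfrak S$ onto $X_1$ with fibres of bounded size, and $s_i\asymp a_i$ on $\mathfrak S$. The Haar measure is proportional to $\prod_{i<j}(a_i/a_j)\,dk\,da\,du$, with $da$ the Haar measure of the diagonal group. Consequently
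$$\operatorname{vol}\{L\in X_1:\ L\text{ has shape }x\}\ll e^{-E(x)}. \tag{3}$$

For $Y\ge2$, let $X_1(Y)$ be the image of the part of $\mathfrak S$ where all the ratios $a_{i+1}/a_i$ are at most $Y$. Only $O((\log Y)^{n-1})$ shapes occur in $X_1(Y)$.

### B. Hecke–Maass forms

We extend functions on $X_1$ to $X$ by invariance under scaling. The Hecke operators are
$$T_m\psi(L)=m^{-(n-1)/2}\sum_{L'\subset L,\ [L:L']=m}\psi(L').$$
A Hecke–Maass cusp form $\varphi$ is an $\mathrm{SO}(n)$-invariant function on $X_1$ that generates an irreducible cuspidal automorphic representation of $\mathrm{PGL}_n$ over $\mathbb Q$. The family $\mathcal F_T$ is an orthonormal basis, consisting of such forms, of the cusp forms with Laplace eigenvalue at most $T^2$. The metric comes from the inner product $\operatorname{tr}(AB^t)$ on $\mathfrak{sl}_n(\mathbb R)$.

Write $T_m\varphi=\lambda_\varphi(m)\varphi$. The Satake parameters $\alpha_1,\dots,\alpha_n$ at $p$ satisfy
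$$\sum_{l\ge0}\lambda_\varphi(p^l)z^l=\prod_{i=1}^n(1-\alpha_iz)^{-1},\qquad \prod_i\alpha_i=1. \tag{4}$$
We set $\sigma_p(\varphi)=\max_i\log_p|\alpha_i|\ge0$. The Ramanujan conjecture asserts that $\sigma_p(\varphi)=0$.

Let $V_\varphi\subset L^2(X_1)$ be the irreducible representation of $\mathrm{PGL}_n(\mathbb R)$ generated by $\varphi$. It consists of cuspidal functions, and $T_m$ acts on it by the scalar $\lambda_\varphi(m)$.

**Lemma 2.1** ([23], [24]). *As a representation of $\mathrm{SO}(n)$, the space $V_\varphi$ is isomorphic to the $L^2$ space of the manifold of complete flags in $\mathbb R^n$.*

Indeed, $V_\varphi$ is generic by [23], and it is $\mathrm O(n)$-spherical after a possible twist by $\operatorname{sgn}\det$. By [24], a generic irreducible representation of $\mathrm{GL}_n(\mathbb R)$ equals its standard module, which here is a full principal series.

In particular $\varphi$ spans the $\mathrm{SO}(n)$-fixed vectors of $V_\varphi$, and the spaces $V_\varphi$ for $\varphi\in\mathcal F_T$ are mutually orthogonal.

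For smooth $\psi$, let $|\nabla\psi(L)|^2$ be the sum of $\big|\frac{d}{ds}\psi(e^{sA}L)|_{s=0}\big|^2$ over an orthonormal basis $\{A\}$ of $\mathfrak{sl}_n(\mathbb R)$.

**Lemma 2.2.** *For $\varphi\in\mathcal F_T$, the space $V_\varphi$ contains a finite orthonormal set $\mathcal B_\varphi$ of smooth functions such that $|\mathcal B_\varphi|\gg T^N$ and $\|\nabla\psi\|_2\le\sqrt3\,T$ for all $\psi\in\mathcal B_\varphi$.*

*Proof.* Let $\{P_i\}$ and $\{K_j\}$ be orthonormal bases of the symmetric and the skew-symmetric matrices in $\mathfrak{sl}_n(\mathbb R)$. Put $\Omega=\sum P_i^2-\sum K_j^2$ and $\Delta_K=-\sum K_j^2$. The Casimir operator $-\Omega$ acts on $V_\varphi$ by the Laplace eigenvalue of $\varphi$.

Let $\mathcal B_\varphi$ be an orthonormal basis of the sum of the eigenspaces of $\Delta_K$ with eigenvalue at most $T^2$. For $\psi\in\mathcal B_\varphi$,
$$\|\nabla\psi\|_2^2=\langle(-\Omega+2\Delta_K)\psi,\psi\rangle\le3T^2.$$
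By Lemma 2.1, $|\mathcal B_\varphi|$ is the number of Laplace eigenvalues up to $T^2$ on the flag manifold. This is a fixed compact manifold of dimension $N$, so Weyl's law gives $|\mathcal B_\varphi|\gg T^N$. ∎

We also need an estimate in the cusp, of a type familiar from [8]. Its proof is in the Appendix.

**Lemma 2.3.** *If $\psi$ is smooth and cuspidal, then*
$$\int_{X_1\setminus X_1(Y)}|\psi|^2\,dL\ll Y^{-2}\|\nabla\psi\|_2^2.$$

From now on we fix $Y=C_0T$, with $C_0=C_0(n)$ so large that
$$\|\psi\|_{L^2(X_1(Y))}\ge\tfrac34\qquad\text{for all }\varphi\in\mathcal F_T,\ \psi\in\mathcal B_\varphi. \tag{5}$$

## III. A new upper bound on the spectral sum

Let $(b_m)$ be a finitely supported complex sequence. We want to bound
$$S=\sum_{\varphi\in\mathcal F_T}\int_{-T}^T|D_\varphi(t)|^2dt,\qquad D_\varphi(t)=\sum_m b_m\lambda_\varphi(m)m^{-it}.$$

### A. Reduction to a count of overlaps

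Let $f$ be the multiple of the indicator function of $\{g\in G:\|g-I\|\le c/T\}$ that has integral one. The constant $c=c(n)\le1/4$ will be fixed in a moment. We have $f\ll T^{n^2}$.

For a function $\psi$ on $X_1$ and $\Lambda\in X$, put $\psi_t(\Lambda)=\psi(\Lambda)\operatorname{covol}(\Lambda)^{-it}$. For $L\in X_1$ define
$$R_t\psi(L)=\int_Gf(g)\,\psi_t(gL)\,dg.$$
The operator $R_t$ preserves each $V_\varphi$.

Every $g$ in the support of $f$ has the form $e^se^A$, with $s\in\mathbb R$, $A\in\mathfrak{sl}_n(\mathbb R)$ and $|s|,\|A\|\ll c/T$. For $\psi\in\mathcal B_\varphi$ and $|t|\le T$ it follows that
$$\|R_t\psi-\psi\|_2\ll\frac cT\big(|t|+\|\nabla\psi\|_2\big)\ll c.$$
Choose $c$ so that the left side is at most $1/4$. Then (5) gives
$$\|R_t\psi\|_{L^2(X_1(Y))}\ge\tfrac12. \tag{6}$$

Now fix $L\in X_1$. Give each sublattice $L'\subset L$ of index $m$ the weight $\beta(L')=b_mm^{-(n-1)/2}$, and thicken it by $f$. This produces a bounded, compactly supported function on $X$:
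$$P_L(\Lambda)=\sum_{L'\subset L}\beta(L')\sum_{g\in G:\ gL'=\Lambda}f(g).$$
For $\psi\in\mathcal B_\varphi$, unfolding gives
$$\int_XP_L\,\psi_t=\sum_{L'}\beta(L')\int_Gf(g)\psi_t(gL')\,dg=\sum_{L'}\beta(L')\,(R_t\psi)_t(L')=D_\varphi(t)\,R_t\psi(L).$$

The union of the sets $\mathcal B_\varphi$ is orthonormal. Bessel's inequality on $X_1$ and Plancherel's theorem in the covolume variable therefore yield
$$\sum_{\varphi\in\mathcal F_T}\sum_{\psi\in\mathcal B_\varphi}\int_{-T}^T|D_\varphi(t)|^2\,|R_t\psi(L)|^2\,dt\le2\pi\|P_L\|_{L^2(X)}^2.$$
Integrate over $L\in X_1(Y)$. By (6) and Lemma 2.2,
$$T^NS\ll\int_{X_1(Y)}\|P_L\|_{L^2(X)}^2\,dL. \tag{7}$$

A second unfolding gives
$$\|P_L\|_{L^2(X)}^2=\sum_{L',L''\subset L}\beta(L')\overline{\beta(L'')}\sum_{h\in G:\ hL'=L''}\int_Gf(g)f(gh^{-1})\,dg.$$
The inner integral is $O(T^{n^2})$. It vanishes unless both $\|h-I\|$ and $\|h^{-1}-I\|$ are at most $1/T$, and this condition is preserved by $(L',L'',h)\mapsto(L'',L',h^{-1})$. Since $2|\beta(L')\beta(L'')|\le|\beta(L')|^2+|\beta(L'')|^2$, we may bound the sum using the weight $|\beta(L')|^2$ alone.

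The lattice $L''$ is determined by $L'$ and $Z=h-I$. As $L'$ and $hL'$ both lie in $L$, the matrix $Z$ maps $L'$ into $L$. Define
$$\mathcal N(L',L)=\#\{Z\in M_n(\mathbb R):\ ZL'\subset L,\ \|Z\|\le1/T\}.$$
Because $n^2-N=d+1$, inequality (7) becomes
$$S\ll T^{d+1}\sum_m|b_m|^2I_m,\qquad I_m=m^{1-n}\int_{X_1(Y)}\sum_{[L:L']=m}\mathcal N(L',L)\,dL. \tag{8}$$

A nonsingular $Z$ with $ZL'\subset L$ satisfies $|\det Z|\ge1/m$. So for $m<T^n$ only singular matrices contribute to $I_m$. In a division algebra the only such element would be zero.

### B. Counting ideals of a given shape

The sublattices of finite index in $L$ correspond to the right ideals of finite index in the order $\operatorname{End}(L)\cong M_n(\mathbb Z)$. The bases of a sublattice correspond to the generators of the ideal, which form one orbit of the unit group. We count short generators and divide by the number of them in each orbit.

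**Lemma 3.1.** *Let $L\in X_1$ have shape $x$. The number of sublattices of $L$ with index $m$ and shape $y$ is*
$$\ll\tau_n(m)\,m^{n-1}\exp\Big(\sum_{i,j}(x_i-y_j)^+-E(y)\Big).$$

*Proof.* Such a sublattice has a basis with $|v_j|\asymp e^{y_j}$. Replacing each $v_j$ by $v_j+\sum_{i<j}c_{ij}v_i$, with integers $0\le c_{ij}\le e^{y_j-y_i}$, produces at least $e^{E(y)}$ different bases. All of them satisfy $|v_j|\le R_j:=Ce^{y_j}$ for a suitable $C=C(n)$.

We now count all tuples $(v_1,\dots,v_n)$ in $L$ with $|v_j|\le R_j$ that generate a sublattice of index $m$. Put $W_0=0$ and
$$W_j=L\cap\operatorname{span}_{\mathbb R}(v_1,\dots,v_j),\qquad e_j=[W_j:W_{j-1}+\mathbb Zv_j].$$
Then $e_1\cdots e_n=m$, so there are $\tau_n(m)$ possibilities for $(e_j)$. Fix one of them.

Suppose that $v_1,\dots,v_{j-1}$ have been chosen. Write $W=W_{j-1}$, and let $\bar L$ be the orthogonal projection of $L$ to $W^\perp$. The projection of $v_j$ is a nonzero element of $e_j\bar L$. Hence the number of choices for $v_j$ is at most
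$$\big(\nu_{\bar L}(R_j/e_j)-1\big)\,\nu_W(2R_j).$$
If the first factor is nonzero, the first minimum of $\bar L$ is at most $R_j/e_j$. By (2), the displayed number is then
$$\ll e_j^{-1}\,\nu_{\bar L}(R_j)\,\nu_W(R_j).$$

The lattice $W$ has rank $j-1$ and contains $j-1$ independent vectors of length at most $R_j$. So every vector of $\bar L$ of length at most $R_j$ lifts to a vector of $L$ of length at most $nR_j$. Adding short vectors of $W$ to these lifts shows that
$$\nu_{\bar L}(R_j)\,\nu_W(R_j)\le\nu_L\big((n+1)R_j\big)\ll\nu_L(R_j).$$

Multiplying over $j$ and using (2), we find that the number of tuples is
$$\ll\frac{\tau_n(m)}m\prod_j\nu_L(R_j)\ll\frac{\tau_n(m)}m\exp\sum_{i,j}(y_j-x_i)^+.$$
If a sublattice with index $m$ and shape $y$ exists, then $\sum_{i,j}(y_j-x_i)=n\log m+O(1)$ by (2). Therefore
$$\sum_{i,j}(y_j-x_i)^+=n\log m+\sum_{i,j}(x_i-y_j)^++O(1).$$
Dividing by $e^{E(y)}$ finishes the proof. ∎

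## IV. Density bounds for Hecke–Maass forms

We can now state the three main results. They hold for every $n\ge2$.

**Proposition 4.1** (Mean value theorem). *For every finitely supported complex sequence $(b_m)$,*
$$\sum_{\varphi\in\mathcal F_T}\int_{-T}^T\Big|\sum_mb_m\lambda_\varphi(m)m^{-it}\Big|^2dt\ll T^{d+1}(\log T)^{n-1}\sum_m|b_m|^2\,\tau_n(m)(\log2m)^{n-1}\Big(1+\frac m{T^n}\Big)^n.$$
*In particular, for sequences supported on $m\le T^n$ the left side is $\ll T^{d+1+\varepsilon}\sum_m|b_m|^2$.*

**Proposition 4.2** (Density theorem). *For all $m\ge1$,*
$$\sum_{\varphi\in\mathcal F_T}|\lambda_\varphi(m)|^2\ll(mT)^\varepsilon\big(T^d+m^{d/n}\big). \tag{9}$$
*For every prime $p\le T$ and every $\sigma\ge0$,*
$$\#\{\varphi\in\mathcal F_T:\ \sigma_p(\varphi)\ge\sigma\}\ll T^{d+\varepsilon}\,(T/p)^{-2n\sigma}. \tag{10}$$

Since $d/n\le n-1$, inequality (9) contains Sarnak's hypothesis (1).

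**Proposition 4.3** (Optimal Diophantine exponent). *Let $p$ be a prime and $\zeta>\frac{n+2}{2n}$. For almost every pair $(z,z_0)$ of points of $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ and all sufficiently small $\eta>0$, there are $\gamma\in\mathrm{SL}_n(\mathbb Z[1/p])$ and an integer $k\ge0$ such that*
$$\operatorname{dist}(\gamma z_0,z)\le\eta,\qquad p^k\gamma\in M_n(\mathbb Z),\qquad p^k\le\eta^{-\zeta}.$$

The number $\frac{n+2}{2n}$ cannot be lowered [9], [12]. In the normalization of [12], the proposition says that the Diophantine exponent $\kappa$ equals $1$. The unconditional bound proved there is $\kappa\le1+O(1/n)$.

**Remark 4.4.** To our knowledge the three propositions are new for every $n\ge4$. We claim no improvement on the Kuznetsov formula for $n\le3$, or on [14] for $\sigma$ near $1/2$. The results concern finite primes and the full family $\mathcal F_T$. Short spectral windows and exceptional parameters at the real place are not treated.

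The proof uses the following piecewise linear inequality, which is verified in the Appendix.

**Lemma 4.5.** *Let $x_1\le\dots\le x_n$ and $y_1\le\dots\le y_n$ be real numbers with $y_j\ge x_j$ for all $j$. Put $w=\frac1n\sum_j(y_j-x_j)$. Then*
$$\sum_{i,j}(x_i-y_j)^++\sum_{i,j}(y_j-x_i-w)^+\le E(x)+E(y).$$

*Proof of Propositions 4.1, 4.2 and 4.3.*

*a) The mean value theorem.* We estimate the quantity $I_m$ in (8). Let $L$ have shape $x$, and let $L'\subset L$ have index $m$ and shape $y$. Passing to a sublattice cannot decrease a successive minimum, so $y_j\ge x_j$ for all $j$. By (2), the number $w$ of Lemma 4.5 equals $\frac1n\log m+O(1)$. In particular, for each $x$ there are $O((\log2m)^{n-1})$ possible shapes $y$.

A matrix counted by $\mathcal N(L',L)$ is determined by its values on a basis of $L'$ with $|v_j|\asymp e^{y_j}$. These values are vectors of $L$ of length $O(e^{y_j}/T)$. Hence (2) gives
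$$\mathcal N(L',L)\ll\exp\sum_{i,j}(y_j-x_i-\log T)^+\ll\Big(1+\frac{m^{1/n}}T\Big)^{n^2}\exp\sum_{i,j}(y_j-x_i-w)^+.$$

Combine this with the volume bound (3) and Lemma 3.1. The contribution of the pair $(x,y)$ to $I_m$ is
$$\ll\tau_n(m)\Big(1+\frac m{T^n}\Big)^n\exp\Big(\sum_{i,j}(x_i-y_j)^++\sum_{i,j}(y_j-x_i-w)^+-E(x)-E(y)\Big).$$
By Lemma 4.5 the exponential is at most one. Summing over $y$ and over the $O((\log T)^{n-1})$ shapes $x$ that occur in $X_1(Y)$, we get
$$I_m\ll\tau_n(m)\,(\log T)^{n-1}(\log2m)^{n-1}\Big(1+\frac m{T^n}\Big)^n.$$
Inserting this in (8) proves Proposition 4.1.

*b) The density theorem.* Apply Proposition 4.1 to a sequence supported at a single $m\le T^n$. The integrand does not depend on $t$, so
$$\sum_{\varphi\in\mathcal F_T}|\lambda_\varphi(m)|^2\ll T^{d+\varepsilon}\qquad(m\le T^n). \tag{11}$$
If $m>T^n$, then $\mathcal F_T$ is contained in the family with parameter $m^{1/n}$, and (11) for that family gives the bound $m^{d/n+\varepsilon}$. This proves (9).

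To pass to Satake parameters we use the Hecke recurrence, as in [3]. Let $\alpha_1$ be a parameter of largest modulus, so that $|\alpha_1|\ge1$. Write
$$\prod_{i\ge2}(1-\alpha_iz)=\sum_{j=0}^{n-1}c_jz^j,\qquad |c_j|\le\binom{n-1}j|\alpha_1|^j.$$
Multiplying (4) by this polynomial gives $\alpha_1^l=\sum_jc_j\lambda_\varphi(p^{l-j})$ for $l\ge n-1$. Thus
$$\max_{0\le j<n}|\lambda_\varphi(p^{l-j})|\ge2^{1-n}|\alpha_1|^{l-n+1}.$$

Let $l$ be the largest integer with $p^l\le T^n$. Since $p\le T$, we have $l\ge n$ and $p^{l-n+1}>(T/p)^n$. Every form with $\sigma_p(\varphi)\ge\sigma$ therefore satisfies
$$\sum_{j=0}^{n-1}|\lambda_\varphi(p^{l-j})|^2\gg(T/p)^{2n\sigma}.$$
Summing over these forms and applying (11) to $p^l,\dots,p^{l-n+1}$ proves (10).

*c) The Diophantine exponent.* The conditional theorem of Jana and Kamber [12] states that if the density hypothesis (1) holds in all ranks, then $\kappa=1$, which is the assertion of Proposition 4.3. The hypothesis holds by (9). ∎

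## Appendix

### A. Proof of Lemma 2.3

For $1\le r<n$, let $\mathfrak S_r$ be the part of $\mathfrak S$ where $a_{r+1}/a_r>Y$. The images of these sets cover $X_1\setminus X_1(Y)$.

Let $U_r\subset U$ be the abelian normal subgroup whose Lie algebra is spanned by the elementary matrices $E_{ij}$ with $i\le r<j$. Let $U_r'$ be its block diagonal complement in $U$. The integrals below do not depend on the fundamental domain chosen for $U(\mathbb R)/U(\mathbb Z)$. We may therefore write $u=u'u''$, where $u'$ runs over a bounded fundamental domain for $U_r'(\mathbb R)/U_r'(\mathbb Z)$ and $u''$ over the torus $U_r(\mathbb R)/U_r(\mathbb Z)$.

Fix $k$, $a$ and $u'$, and put $g=kau'u''$. By cuspidality, the function $u''\mapsto\psi(g\mathbb Z^n)$ has mean zero on the torus. Its derivative in the direction $E_{ij}$ is the derivative of $\psi$ along $gE_{ij}g^{-1}$.

Conjugation by $u'u''$ preserves the Lie algebra of $U_r$ and is bounded on it. Conjugation by $a$ multiplies each $E_{ij}$ in that algebra by $a_i/a_j\ll a_r/a_{r+1}<1/Y$. Hence $\|gE_{ij}g^{-1}\|\ll1/Y$, and the Poincaré inequality on the torus gives
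$$\int|\psi(g\mathbb Z^n)|^2\,du''\ll Y^{-2}\int|\nabla\psi(g\mathbb Z^n)|^2\,du''.$$
Integrate over the remaining variables of $\mathfrak S_r$ and sum over $r$. The lemma follows because $\mathfrak S\to X_1$ has fibres of bounded size. ∎

### B. Proof of Lemma 4.5

For $i>j$ put $A_{ij}=x_i-x_j\ge0$ and $B_{ij}=y_i-y_j\ge0$.

In the first sum of the lemma, the terms with $i\le j$ vanish. For $i>j$, the inequalities $y_j\ge x_j$ and $x_i\le y_i$ give $(x_i-y_j)^+\le\min(A_{ij},B_{ij})$. Since $E(x)+E(y)=\sum_{i>j}(A_{ij}+B_{ij})$, it is enough to prove
$$\sum_{i,j}(y_j-x_i-w)^+\le\sum_{i>j}\max(A_{ij},B_{ij}). \tag{12}$$

Put $\delta_j=y_j-x_j-w$. Then $\sum_j\delta_j=0$ and $B_{ij}-A_{ij}=\delta_i-\delta_j$. The $n^2$ numbers $y_j-x_i-w$ add up to zero, so the left side of (12) is half the sum of their absolute values. It equals
$$\frac12\sum_j|\delta_j|+\frac12\sum_{i>j}\big(|A_{ij}+\delta_i|+|A_{ij}-\delta_j|\big).$$

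For real $u,v$ we have $|u|+|v|=\max(|u+v|,|u-v|)$. Hence
$$|A_{ij}+\delta_i|+|A_{ij}-\delta_j|=\max\big(A_{ij}+B_{ij},\,|\delta_i+\delta_j|\big).$$
Also $2\max(A_{ij},B_{ij})=A_{ij}+B_{ij}+|\delta_i-\delta_j|$. So (12) is equivalent to
$$\sum_j|\delta_j|+\sum_{i>j}Q_{ij}\le0,\qquad Q_{ij}=\big(|\delta_i+\delta_j|-A_{ij}-B_{ij}\big)^+-|\delta_i-\delta_j|. \tag{13}$$

Split the indices into two classes, according to whether $\delta_j>0$ or $\delta_j\le0$. Let the first class have $q$ elements. The sum of $|\delta_j|$ over each class is the same number $\Sigma$.

If $i$ and $j$ lie in different classes, then $|\delta_i+\delta_j|\le|\delta_i-\delta_j|\le A_{ij}+B_{ij}$, so $Q_{ij}=-|\delta_i|-|\delta_j|$. These pairs contribute
$$-(n-q)\Sigma-q\Sigma=-n\Sigma.$$

If $i$ and $j$ lie in the same class, then $Q_{ij}\le|\delta_i|+|\delta_j|$. These pairs contribute at most
$$(q-1)\Sigma+(n-q-1)\Sigma=(n-2)\Sigma.$$

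The left side of (13) is therefore at most $2\Sigma-n\Sigma+(n-2)\Sigma=0$. ∎
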